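\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
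\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Eul}{\mathrm{Eul}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On Stickelberger elements for totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any totally imaginary number field. For a set of primes $\ell$ of positive density there is an abelian variety over $\overline{\FF}_\ell$ with complex multiplication by $k$, even when $k$ contains no CM field. We use it to attach Stickelberger elements, with coefficients modulo divisors of $\ell^2-1$, to the abelian extensions of $k$ in which the primes above $\ell$ split. We prove that these elements form an Euler system and satisfy a refined class number formula, with the order of vanishing and the leading term that the leading term conjecture for $\mathbb{G}_m$ predicts for the reduction of Rubin--Stark elements modulo $\ell$. When $k$ is imaginary quadratic we show that they recover the reduction of elliptic units. This leads to a conjectural geometric formula for Rubin--Stark elements modulo $\ell$ over every totally imaginary field.
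\end{abstract}

\maketitle

\section{Introduction}

The abelian Stark conjectures predict that the leading terms at $s=0$ of the $L$-functions of an abelian extension $K/k$ come from an element in an exterior power of the units of $K$, the Rubin--Stark element \cite{R}. Burns, Kurihara and Sano \cite{BKS} showed that a single statement, their leading term conjecture ${\rm LTC}(K/k)$, controls the fine properties of this element. In particular it implies the refined class number formulas of Mazur and Rubin \cite{MR} and of Sano \cite{Sa}.

The basic difficulty is that for most fields $k$ there is no construction of such elements. One has cyclotomic units over $\QQ$, elliptic units over imaginary quadratic fields and, since the work of Radchenko and Wheeler \cite{RW}, algebraic Stark invariants over real quadratic fields. If $k$ is totally real, or contains a CM field, then one can at least form Stickelberger elements and $p$-adic $L$-functions from critical values of Hecke $L$-functions \cite{DR,KS,KS2}. A totally imaginary field with no CM subfield has no critical values at all.

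The aim of this article is to construct Stickelberger elements for \emph{every} totally imaginary field, and to prove a refined class number formula for them. Our starting point is that every such field has a theory of complex multiplication in suitable positive characteristics. The main results are Theorems \ref{MT1} and \ref{MT2}.

We say at the outset that this falls short of the main goal of the subject. We prove no new case of the Rubin--Stark conjecture or of ${\rm LTC}(K/k)$. When $[k:\QQ]>2$ the comparison of our elements with complex $L$-values is established only for the leading term at the trivial character, and otherwise remains a conjecture.

\subsection{}\label{data}
Let $k$ be a totally imaginary field of degree $2r$. We call a prime number $\ell$ \emph{admissible} if it is unramified in $k$ and every prime of $k$ above it has degree two. Complex conjugation acts without fixed points on $\Hom(k,\CC)$, so the admissible primes have positive density by the Chebotarev density theorem.

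Fix an admissible $\ell$ and write $L=\{\lambda_1,\dots,\lambda_r\}$ for the set of primes above it. Put $q=\ell^2$, fix a divisor $m$ of $q-1$, and put $\Lambda=\ZZ/m$. We also fix the following data.
\begin{itemize}
\item A set $T=\{\ft\}$, where $\ft\nmid m\ell$ is a prime of $k$ such that no non-trivial root of unity of $k$ is congruent to $1$ modulo $\ft$.
\item A set $S=S_\infty(k)\cup\{v_0,\dots,v_s\}$, where $s\ge0$ and the $v_i$ are distinct primes that do not divide $\ell\ft$.
\item A finite abelian extension $K/k$, with group $G$, which is unramified outside $S$ and in which each $\lambda_i$ splits completely.
\end{itemize}

In \S\ref{cm} we choose an abelian variety $A$ of dimension $r$ over $\overline{\FF}_\ell$ with an action of $\cO_k$. Its tangent space, together with a choice of primitive $m$-th root of unity, gives surjective `discrete logarithms'
\[ \log_i:(\cO_k/\lambda_i)^\times\longrightarrow\Lambda \qquad(1\le i\le r). \]
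From the torsion points and the purely inseparable endomorphisms of $A$ we then construct an element
\[ \theta^{\ell}_{K/k,S,T}\in\Lambda[G] \]
(see Definition \ref{deftheta}). The field $K$ enters the definition only through the reciprocity map, and no $L$-function is used.

Put $\cI_i=I(G_{v_i})\ZZ[G]$ and $\cJ=\cI_1\cdots\cI_s$, with $\cJ=\ZZ[G]$ if $s=0$. Let $u_1,\dots,u_{r+s}$ be a basis of $\cO^\times_{k,S,T}$. We define a regulator $R^\ell_{K/k,S,T}\in\Lambda[G]$ as the determinant of the matrix whose $j$-th row is
\[ \bigl(\log_1(u_j),\dots,\log_r(u_j),\ \rec_{v_1}(u_j)-1,\dots,\rec_{v_s}(u_j)-1\bigr). \]

\begin{theorem}\label{MT1}
For every totally imaginary field $k$ and all data as above, the following claims hold.
\begin{itemize}
\item[(i)] If $k\subset K'\subset K$, then $\theta^\ell_{K/k,S,T}$ restricts to $\theta^\ell_{K'/k,S,T}$. If $v$ is a prime outside $S\cup L\cup T$, then
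\[ \theta^\ell_{K/k,S\cup\{v\},T}=(1-\Fr_v^{-1})\,\theta^\ell_{K/k,S,T}. \]
\item[(ii)] The element $\theta^\ell_{K/k,S,T}$ belongs to $\cJ\Lambda[G]$.
\item[(iii)] With a sign that does not depend on $K$, one has
\[ \theta^\ell_{K/k,S,T}\equiv\pm\, h_{k,S,T}\,R^\ell_{K/k,S,T}\pmod{I(G)\cJ\Lambda[G]}. \]
\end{itemize}
\end{theorem}

Claim (iii) is an analogue of the refined class number formula of Gross \cite{G}. For a totally imaginary field and $s\geq 0$ as above, both sides of Gross's own formula vanish, because the complex places split completely. Here the $r$ complex places are replaced by the $r$ primes above $\ell$. The following consequence shows that the resulting formula does detect class numbers.

\begin{corollary}\label{MC1}
Fix $k$, $S$ and $T$, with $s=0$. For all but finitely many primes $p$, and every power $m$ of $p$, there are infinitely many admissible primes $\ell\equiv1\pmod m$ for which $R^\ell_{k/k,S,T}$ is a unit. For each of them one has
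\[ h_{k,S,T}\equiv\pm\,\theta^\ell_{k/k,S,T}/R^\ell_{k/k,S,T}\pmod m. \]
\end{corollary}

\subsection{}
We next explain the expected relation to Rubin--Stark elements. Assume in this subsection that $\cO^\times_{K,S,T}$ is torsion-free. Write $\epsilon_{K/k,S,T}$ for the Rubin--Stark element relative to the $r$ complex places of $k$, as in \cite[\S5.1]{BKS}.

Fix a prime $w_i$ of $K$ above each $\lambda_i$. Its residue field is $\cO_k/\lambda_i$, and so we can define a homomorphism of $G$-modules
\[ \Log_i:\cO^\times_{K,S,T}\longrightarrow\Lambda[G],\qquad u\mapsto\sum_{\sigma\in G}\log_i(\sigma u\bmod w_i)\,\sigma^{-1}. \]
Since $\cO^\times_{K,S,T}$ is $\ZZ$-free, each $\Log_i$ lifts to a homomorphism of $G$-modules with values in $\ZZ[G]$. If the Rubin--Stark conjecture holds, we can therefore evaluate $\Log_\ell=\Log_1\wedge\dots\wedge\Log_r$ on $\epsilon_{K/k,S,T}$ to get an element of $\Lambda[G]$.

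\begin{conjecture}\label{conj}
There is an element $\sigma$ of $G$ such that
\[ \theta^\ell_{K/k,S,T}=\pm\,\sigma\cdot\Log_\ell(\epsilon_{K/k,S,T}). \]
\end{conjecture}

The factor $\pm\sigma$ reflects the choices of places and of orderings on the right hand side. Theorem \ref{MT1} has the following consequence.

\begin{corollary}\label{MC2}
If ${\rm LTC}(K/k)$ holds, then the equality of Conjecture \ref{conj} holds modulo $I(G)\cJ\Lambda[G]$. In particular this is so if $[K:k]\le2$, or if $K$ is abelian over $\QQ$.
\end{corollary}

Our second main result treats all characters when $r=1$.

\begin{theorem}\label{MT2}
Let $k$ be imaginary quadratic, and take $A$ to be the reduction of an elliptic curve with complex multiplication by $\cO_k$. If $\ft\nmid6$ and $m$ is prime to the number of roots of unity in $K$, then Conjecture \ref{conj} holds.
\end{theorem}

For $r=1$ our elements are thus the discrete logarithms of elliptic units. Elements of this kind are the annihilators of class groups in the work of Thaine \cite{Th} and Rubin \cite{R0}.

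\subsection{}
We now indicate what is taken from earlier work.

The use of polylogarithm classes that are equivariant for a group of units follows Beilinson, Kings and Levin \cite{BKL}, who worked with real tori, and Kings and Sprang \cite{KS}, who worked with CM abelian schemes. Related constructions are due to Bergeron, Charollois and Garc\'ia \cite{BCG} and to Sharifi and Venkatesh \cite{SV}. The cocycles used in \S\ref{cnf} to bound the order of vanishing are those of Dasgupta and Spie\ss\ \cite{DS}. Hirose \cite{Hi} proved Gross's refined class number formula by a related analysis of the Shintani cocycle. The idea that a refinement of the polylogarithm, equivariant for partial Frobenius maps, should produce Rubin--Stark elements belongs to the plectic programme of Nekov\'a\v r and Scholl \cite{NS} for totally real and CM fields.

The new point is the passage to characteristic $\ell$ for a field that need have no CM subfield. It does two things. It provides an abelian variety on which $k$ acts. It also provides more symmetries: the Eisenstein class has degree $2r-1$ and $\cO_k^\times$ has rank only $r-1$, but the $\ell$-units, which have rank $2r-1$, act on the \'etale site of $A$. The classes $\log_i$ then appear in the Euler class of this action at the origin (Proposition \ref{euler}).

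\subsection{}
We end the introduction with some notation. For a finite set $\Sigma$ of places of $k$ that contains $S_\infty(k)$ but not $\ft$, we write $\cO^\times_{k,\Sigma,T}$ for the group of $\Sigma$-units congruent to $1$ modulo $\ft$. We write $\Cl^T_\Sigma(k)$ for the ray class group of $\cO_{k,\Sigma}$ modulo $\ft$, and $h_{k,\Sigma,T}$ for its order. For a prime $v$ we write $G_v$ for its decomposition group and $\rec_v:k_v^\times\to G_v$ for the reciprocity map, which sends uniformizers to the arithmetic Frobenius $\Fr_v$ if $v$ is unramified. The augmentation ideal of $\ZZ[H]$ is $I(H)$.

For a locally profinite set $X$ and an abelian group $N$, we write $C_c(X,N)$ for the group of locally constant functions $X\to N$ of compact support, and $\one_Z$ for the characteristic function of $Z\subset X$. A group acting on $X$ acts on functions by $(\gamma f)(x)=f(\gamma^{-1}x)$. If $U$ is free abelian of rank $n$, then $[U]$ is a generator of $H_n(U,\ZZ)$.

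We put $\FF=\overline{\FF}_\ell$, fix a generator $\zeta$ of $\mu_m(\FF)$, and use it to identify $\mu_m$ with $\Lambda$. Cohomology of schemes is \'etale cohomology.

\section{Complex multiplication in characteristic $\ell$}\label{cm}

In this section we construct the abelian variety $A$, and a cover of it on which a large subgroup of $k^\times$ acts.

\subsection{The abelian variety}

\begin{proposition}\label{av}
There is an abelian variety $A$ of dimension $r$ over $\FF$, with an action of $\cO_k$, that has the following properties.
\begin{itemize}
\item[(i)] For each prime $v\nmid\ell$ the Tate module $T_vA$ is free of rank one over $\cO_v$. The group $A(\FF)$ has no $\ell$-torsion.
\item[(ii)] A non-zero $\alpha\in\cO_k$ acts as an isogeny of degree $\N\alpha$, whose inseparable degree is a power of $q$.
\item[(iii)] The formal group of $A$ is a product $\cG_1\times\dots\times\cG_r$, where $\cG_i$ has dimension one and height two, and $\cO_k$ acts on $\cG_i$ through an action of $\cO_{\lambda_i}$.
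\end{itemize}
\end{proposition}

\begin{proof}
Let $E$ be a supersingular elliptic curve over $\FF$. Then $B=\End(E)\otimes\QQ$ is the quaternion algebra ramified at $\ell$ and $\infty$. All local degrees of $k$ above these two places are equal to two, so $B\otimes k\cong M_2(k)$. Hence $k^2$ is a right $B$-vector space of dimension $r$ with a commuting action of $k$. This embeds $k$ into $M_r(B)=\End(E^r)\otimes\QQ$. We take for $A$ a variety isogenous to $E^r$ on which the maximal order $\cO_k$ acts.

Let $\alpha$ generate $k$ over $\QQ$, and let $p\ne\ell$. The characteristic polynomial of $\alpha$ on $V_pA$ has rational coefficients and degree $2r$, so it is the minimal polynomial of $\alpha$. Hence $V_pA$ is free of rank one over $k\otimes\QQ_p$. As $A$ is supersingular, claim (i) follows, and so does the formula for the degree. The inseparable degree is the $\ell$-part of the degree. It is a power of $q$ because $\N\lambda_i=q$.

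The $\ell$-divisible group of $A$ is connected, and the idempotents of $\cO_k\otimes\ZZ_\ell=\prod_i\cO_{\lambda_i}$ decompose it as $\prod_i\cG_i$. Suppose that $\lambda_i^h=(\alpha)$ with $h>0$. Then $\alpha$ has degree $q^h$. It is invertible on $\cG_j$ for $j\ne i$, and is a unit times $\ell^h$ on $\cG_i$. So $\cG_i$ has height two. All its slopes are $1/2$, and so it has dimension one.
\end{proof}

The action of $\cO_{\lambda_i}$ on the tangent line of $\cG_i$ is a ring homomorphism $\iota_i:\cO_{\lambda_i}\to\FF$ with image $\FF_q$. We define a homomorphism $\log_i:k_{\lambda_i}^\times\to\Lambda$ by
\[ \log_i(\ell)=0,\qquad \iota_i(u)^{(q-1)/m}=\zeta^{\log_i(u)}\quad(u\in\cO_{\lambda_i}^\times). \]
We write $\ord_i$ for the normalized valuation at $\lambda_i$.

\subsection{The universal cover}
Order $M=\cO_k\setminus\ft$ by divisibility and put
\[ \cS=\varprojlim_{\alpha\in M}A=\{(x_\alpha)_{\alpha\in M}:\ \beta x_{\alpha\beta}=x_\alpha\text{ for all }\alpha,\beta\in M\}. \]
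This is a scheme over $\FF$, since the transition maps are finite. Every element of $M$ acts invertibly on it. In particular, the torsion-free group
\[ \Gamma=\{\gamma\in k^\times:\ord_\ft(\gamma-1)>0\} \]
acts on $\cS$.

Let $\bA$ be the restricted product of the fields $k_v$ over the primes $v\nmid\ell\ft$, and let $\widehat\cO=\prod_{v\nmid\ell\ft}\cO_v$. By Proposition \ref{av}(i) one has
\[ \cS(\FF)=V\oplus A[\ft^\infty](\FF),\qquad V=\Bigl(\prod_{v\nmid\ell\ft}T_vA\Bigr)\otimes\QQ, \]
and $V$ is free of rank one over $\bA$. A compact open subset of $V$ is the inverse image of a finite set of points under one of the projections $\cS\to A$. In particular it is Zariski closed in $\cS$.

We fix a non-zero point $t\in A[\ft](\FF)$ and regard it as a point of $\cS$. The points $0$ and $t$ are fixed by $\Gamma$, and $t\notin V$. We put $V^\circ=V\setminus\{0\}$.

For $\Omega=V$ or $V^\circ$, we write $H^i_\Omega(\cS,\Lambda)$ for the direct limit of the groups $H^i_Z(\cS,\Lambda)$ over the compact open subsets $Z$ of $\Omega$.

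\begin{lemma}\label{coh}\
\begin{itemize}
\item[(i)] One has $H^0(\cS,\Lambda)=\Lambda$, and $H^i(\cS,\Lambda)=0$ for $i>0$.
\item[(ii)] The group $H^i_\Omega(\cS,\Lambda)$ vanishes for $i\ne2r$, and there is an isomorphism of $\Gamma$-modules $H^{2r}_\Omega(\cS,\Lambda)\cong C_c(\Omega,\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
\'Etale cohomology turns the inverse limits that define $\cS$ and $\cS\setminus Z$ into direct limits \cite[Exp.~VII, \S5]{SGA4}. The integer $m$ lies in $M$ and acts on $H^i(A,\Lambda)$ as $m^i$. This proves (i).

Let $F\subset A(\FF)$ be finite. By purity, $H^i_F(A,\Lambda)$ vanishes for $i\ne2r$, and for $i=2r$ it is free on the cycle classes ${\rm cl}(x)$ with $x\in F$. If $\beta\in M$ has inseparable degree $d$, then
\[ \beta^*{\rm cl}(x)=d\sum_{\beta y=x}{\rm cl}(y). \]
Proposition \ref{av}(ii) gives $d\equiv1\pmod m$. So $\beta^*$ is simply the pull-back of functions. This describes both the transition maps and the action of $\Gamma$, and proves (ii).
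\end{proof}

\section{The Eisenstein class}\label{eis}

In this section we define a cohomology class for $\Gamma$ with values in distributions on $V^\circ$, and compute the obstruction to extending it over the origin.

\subsection{The construction}
Put $D(V^\circ)=\Hom(C_c(V^\circ,\ZZ),\Lambda)$. Since $C_c(V^\circ,\ZZ)$ is a free abelian group, one has
\[ \Ext^n_{\Lambda[\Gamma]}(C_c(V^\circ,\Lambda),\Lambda)=H^n(\Gamma,D(V^\circ)). \]
For every abelian group $N$ there is a pairing $D(V^\circ)\times C_c(V^\circ,N)\to\Lambda\otimes N$, which we use to form cup products.

Let $j$ be the inclusion of $\cS\setminus\{t\}$ in $\cS$. Choose an injective resolution $I^\bullet$ of $j_!\Lambda$ in the category of $\Gamma$-equivariant \'etale sheaves of $\Lambda$-modules on $\cS$. Its terms stay injective when the action is forgotten, because the forgetful functor has an exact left adjoint. Consider the complexes of $\Lambda[\Gamma]$-modules
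\[ C'\subset C''\subset C. \]
Here $C$ is the complex of global sections of $I^\bullet$, and $C'$ and $C''$ consist of the sections that are supported on a compact open subset of $V^\circ$ and of $V$ respectively. Since $t\notin V$, Lemma \ref{coh} gives isomorphisms in the derived category
\[ C\cong0,\qquad C'\cong C_c(V^\circ,\Lambda)[-2r],\qquad C''\cong C_c(V,\Lambda)[-2r],\qquad C''/C'\cong\Lambda[-2r]. \]
The stalk $I^\bullet_0$ at the fixed point $0$ is a resolution of the trivial module $\Lambda$. The natural map $C\to I_0^\bullet$ vanishes on $C'$.

\begin{definition}
The \emph{Eisenstein class} $\Eis\in H^{2r-1}(\Gamma,D(V^\circ))$ is the composite
\[ C_c(V^\circ,\Lambda)[1-2r]\cong C'[1]\cong C/C'\longrightarrow I^\bullet_0\cong\Lambda. \]
The \emph{Euler class} $\Eul\in H^{2r}(\Gamma,\Lambda)$ is the composite
\[ \Lambda[-2r]\cong C''/C'\longrightarrow I^\bullet_0\cong\Lambda. \]
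\end{definition}

Let $\partial\in H^1(\Gamma,C_c(V^\circ,\ZZ))$ be the class of the extension
\[ 0\longrightarrow C_c(V^\circ,\ZZ)\longrightarrow C_c(V,\ZZ)\xrightarrow{\,f\mapsto f(0)\,}\ZZ\longrightarrow0. \]

\begin{lemma}\label{residue}
One has $\Eis\cup\partial=\pm\Eul$.
\end{lemma}

\begin{proof}
The composite $C''/C'\to C/C'\cong C'[1]$ is the connecting morphism of $0\to C'\to C''\to C''/C'\to0$. Up to sign this is the reduction of $\partial$ modulo $m$. The claim follows because the map $C''/C'\to I^\bullet_0$ factors through $C/C'$.
\end{proof}

\subsection{The Euler class}

\begin{proposition}\label{euler}
On every finitely generated subgroup of $\Gamma$ one has
\[ \Eul=\pm\,\ord_1\cup\log_1\cup\dots\cup\ord_r\cup\log_r. \]
\end{proposition}

\begin{proof}
We first reduce to a computation on each $\cG_i$. Let $X_i$ be a parameter on $\cG_i$, so that the completed local ring of $A$ at $0$ is $\FF[[X_1,\dots,X_r]]$. Put
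\[ \cD=\varprojlim_{M}\Spec\FF[[X_1,\dots,X_r]],\qquad \cD_i=\varprojlim_M\Spec\FF[[X_i]]. \]
These schemes are strictly local, and we write $o$ for their closed points. There are $\Gamma$-equivariant morphisms $\cD\to\cS$ and $\cD\to\cD_i$.

The transition maps in both limits are universal homeomorphisms, so they do not change the \'etale site \cite[Exp.~VIII, \S1]{SGA4}. Absolute purity \cite{Fu} therefore shows that $H^n_o(\cD,\Lambda)$ vanishes for $n\ne2r$. It also shows that $H^{2r}_o(\cD,\Lambda)$ is free of rank one on ${\rm cl}(o)$, the cup product of the classes of the divisors $X_i=0$. The same holds for $\cD_i$, with $r$ replaced by $1$.

The inverse image in $\cD$ of a compact open set $Z\subset V$ is $\{o\}$ if $0\in Z$, and is empty otherwise. The point $t$ is not in the image of $\cD$. Pull-back to $\cD$ thus gives a commutative square in the derived category of $\Lambda[\Gamma]$-modules
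\[ \begin{CD}
C''/C' @>>> I^\bullet_0\\
@VVV @VVV\\
R\Gamma_o(\cD,\Lambda) @>>> R\Gamma(\cD,\Lambda).
\end{CD} \]
Both vertical arrows are isomorphisms, the left one because it sends $1$ to ${\rm cl}(o)$.

It follows that $\Eul$ is obtained, by forgetting supports, from the unique $\Gamma$-equivariant class with support in $o$ that lifts ${\rm cl}(o)$. The cup product of the corresponding classes on $\cD_1,\dots,\cD_r$ is such a lift. Hence
\[ \Eul=\pm\Eul_1\cup\dots\cup\Eul_r, \]
where $\Eul_i\in H^2(\Gamma,\Lambda)$ is the morphism $R\Gamma_o(\cD_i,\Lambda)\to R\Gamma(\cD_i,\Lambda)$.

The cone of this morphism is $R\Gamma(\cD_i\setminus\{o\},\Lambda)$. Its $H^1$ is generated by the $\mu_m$-torsor $Y^m=X_i$. Up to sign, $\Eul_i$ is thus the obstruction to making this torsor equivariant. In other words, it is the class of the central extension of $\Gamma$ by $\mu_m$ formed by the lifts of elements of $\Gamma$ to the torsor.

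We compute the commutator pairing of this extension. The action of $\Gamma$ on $\cD_i$ extends to $k_{\lambda_i}^\times=\ell^{\ZZ}\times\cO_{\lambda_i}^\times$. A unit $u$ acts by $X_i\mapsto\iota_i(u)X_i+\cdots$. As $\cG_i$ has height two, $\ell$ acts by $X_i\mapsto cX_i^q+\cdots$ with $c\ne0$. These substitutions lift to
\[ Y\mapsto aY(1+\cdots)\quad\text{and}\quad Y\mapsto bY^q(1+\cdots),\qquad\text{where } a^m=\iota_i(u),\ b^m=c. \]
Both commute with $\mu_m$, since $q\equiv1\pmod m$.

A comparison of leading coefficients shows that the lifts of two units commute. The two composites of the displayed lifts have leading coefficients $a^qb$ and $ab$, whose ratio is $\iota_i(u)^{(q-1)/m}$. The commutator pairing is therefore
\[ (\alpha,\beta)\mapsto\pm\bigl(\ord_i(\alpha)\log_i(\beta)-\ord_i(\beta)\log_i(\alpha)\bigr). \]
A class in $H^2$ of a finitely generated free abelian group is determined by its commutator pairing. Hence $\Eul_i=\pm\ord_i\cup\log_i$ on every such subgroup of $\Gamma$.
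\end{proof}

\section{Stickelberger elements}\label{stick}

In this section we define $\theta^\ell_{K/k,S,T}$ and prove Theorem \ref{MT1}(i).

\subsection{The definition}
We fix an $\bA$-basis of $V$, and so identify $V$ with $\bA$. Let $\rec:\bA^\times\to G$ be the product of the local reciprocity maps. It is trivial on $\Gamma$ by Artin reciprocity, because the places in $S_\infty(k)\cup L$ split completely in $K$ and $\ft$ is unramified.

Put $Y=\bigoplus_{v\nmid\ell\ft}\ZZ$. The divisor map $\dv:\Gamma\to Y$ has finite cokernel. Its kernel is
\[ U=\cO^\times_{k,S_\infty(k)\cup L,T}, \]
which is free abelian of rank $2r-1$. We fix the generator $[U]$.

For $y=(y_v)\in Y$ we define functions $\varphi_{y,v}:k_v\to\ZZ[G]$ by
\[ \varphi_{y,v}=\begin{cases}\rec_v\cdot\one_{\{\ord_v=y_v\}}&\text{if }v\in S,\\ \Fr_v^{\,y_v}\cdot\one_{\{\ord_v\ge y_v\}}&\text{if }v\notin S,\end{cases} \]
and put $\varphi_y=\varphi^S_y=\bigotimes_v\varphi_{y,v}$. Since $S$ contains the finite place $v_0$, this function lies in $C_c(V^\circ,\ZZ[G])$. For $\gamma\in\Gamma$ one has
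\begin{equation}\label{equiv}
\gamma\varphi_y=\rec(\gamma)^{-1}\varphi_{y+\dv\gamma}=\varphi_{y+\dv\gamma}.
\end{equation}
In particular $\varphi_y$ is fixed by $U$, and we obtain a class $\Eis\cup\varphi_y$ in $H^{2r-1}(U,\Lambda[G])$.

\begin{definition}\label{deftheta}
The \emph{Stickelberger element} of $(K/k,S,T)$ in characteristic $\ell$ is
\[ \theta^\ell_{K/k,S,T}=\sum_{y\in Y/\dv\Gamma}\langle\Eis\cup\varphi_y,[U]\rangle\in\Lambda[G]. \]
\end{definition}

The restriction of $\Eis$ to $U$ is invariant under $\Gamma$. By (\ref{equiv}), each term therefore depends only on the class of $y$. A change of the basis of $V$ multiplies $\theta^\ell_{K/k,S,T}$ by an element of $G$.

\subsection{The proof of Theorem \ref{MT1}(i)}
Compatibility with restriction is clear from the definition. Let $v$ be a prime outside $S\cup L\cup T$, and write $[v]$ for the corresponding basis element of $Y$. Then
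\[ \varphi_y^{S\cup\{v\}}=\varphi^S_y-\Fr_v^{-1}\varphi^S_{y+[v]}. \]
Summing over $y$ gives the second assertion. \qed

\section{The refined class number formula}\label{cnf}

In this section we prove claims (ii) and (iii) of Theorem \ref{MT1}, and then Corollaries \ref{MC1} and \ref{MC2}. We abbreviate $\theta^\ell_{K/k,S,T}$ to $\theta$.

\subsection{A cup product formula}
Put
\[ \Gamma_S=\cO^\times_{k,S\cup L,T}, \]
which is free abelian of rank $2r+s$. Write $Y=Y_S\oplus Y^S$, where $Y_S=\ZZ^{s+1}$ is the part supported on $v_0,\dots,v_s$. Let $\mathcal{Z}\subset Y^S$ be a set of representatives for the cokernel of $\Gamma\to Y^S$, which is $\Cl^T_{S\cup L}(k)$. For $z\in\mathcal{Z}$ put
\[ \sigma_z=\prod_{v\notin S}\Fr_v^{\,z_v}\in G,\qquad \one_z=\bigotimes_{v\notin S}\one_{\{\ord_v\ge z_v\}}, \]
where $v$ runs over primes that do not divide $\ell\ft$.

For $0\le i\le s$ we let $k_{v_i}^\times$ act on $C_c(k_{v_i},\ZZ[G])$ by the twisted action
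\[ (a*f)(x)=\rec_{v_i}(a)f(a^{-1}x). \]
The product of the maps $\rec_{v_0},\dots,\rec_{v_s}$ is trivial on $\Gamma_S$. Hence the map
\[ (f_0,\dots,f_s)\mapsto f_0\otimes\dots\otimes f_s\otimes\one_z\in C_c(V,\ZZ[G]) \]
is $\Gamma_S$-equivariant, for the untwisted action on the target. Its value lies in $C_c(V^\circ,\ZZ[G])$ whenever $f_0(0)=0$. We use this map to form cup products.

Define a cocycle $b_i:k_{v_i}^\times\to C_c(k_{v_i}^\times,\ZZ[G])$ for the twisted action by
\[ b_i(a)=\rec_{v_i}\cdot(\one_{\cO_{v_i}}-\one_{a\cO_{v_i}}). \]
We put
\[ \xi_z=b_0\cup\dots\cup b_s\cup\one_z\in H^{s+1}(\Gamma_S,C_c(V^\circ,\ZZ[G])). \]

\begin{lemma}\label{cup}
One has $\theta=\pm\sum_{z\in\mathcal{Z}}\sigma_z\langle\Eis\cup\xi_z,[\Gamma_S]\rangle$, with a sign that does not depend on $K$.
\end{lemma}

\begin{proof}
The pairs $(y,z)$ with $y\in Y_S/\dv\Gamma_S$ and $z\in\mathcal{Z}$ represent $Y/\dv\Gamma$. Fix $z$. By (\ref{equiv}), the rule $[y]\mapsto\varphi_{(y,z)}$ is a homomorphism of $\Gamma_S$-modules
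\[ \Phi_z:\ZZ[Y_S]\longrightarrow C_c(V^\circ,\ZZ[G]). \]

The group $H^1(\ZZ,\ZZ[\ZZ])$ is generated by the cocycle that sends $n>0$ to $[0]+\dots+[n-1]$. Let $\beta\in H^{s+1}(Y_S,\ZZ[Y_S])$ be the product of $s+1$ copies of this class. The definitions give $\Phi_z(\dv^*\beta)=\sigma_z\xi_z$. Moreover $\beta\cap[Y_S]$ is a generator of $H_0(Y_S,\ZZ[Y_S])=\ZZ$.

Choose a decomposition $\Gamma_S=U\times\Gamma'$. Then $\dv$ identifies $\Gamma'$ with a subgroup of finite index in $Y_S$. The transfer of $[Y_S]$ is $\pm[\Gamma']$, so
\[ \beta|_{\Gamma'}\cap[\Gamma']=\pm\sum_{y\in Y_S/\Gamma'}[y]\quad\text{in }H_0(\Gamma',\ZZ[Y_S]). \]
Hence $\dv^*\beta\cap[\Gamma_S]$ is the image of $\pm\sum_y[U]\otimes[y]$ in $H_{2r-1}(\Gamma_S,\ZZ[Y_S])$. Now apply $\Phi_z$, pair with $\Eis$, and sum over $z$.
\end{proof}

\subsection{The proof of Theorem \ref{MT1}(ii)}
For $1\le i\le s$ we change $b_i$ by a coboundary in the larger module $C_c(k_{v_i},\ZZ[G])$, by setting
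\[ b_i'(a)=b_i(a)-(\one_{\cO_{v_i}}-a*\one_{\cO_{v_i}}). \]
For $x\ne0$ one has
\[ b_i'(a)(x)=(\rec_{v_i}(x)-1)\one_{\cO_{v_i}}(x)-(\rec_{v_i}(x)-\rec_{v_i}(a))\one_{a\cO_{v_i}}(x), \]
whilst
\begin{equation}\label{atzero}
b_i'(a)(0)=\rec_{v_i}(a)-1.
\end{equation}
So $b_i'$ takes values in $C_c(k_{v_i},\cI_i)$.

We leave $b_0$ unchanged, so that all products are still supported on $V^\circ$. It follows that $\xi_z$ is the image of the class
\[ \xi_z'=b_0\cup b_1'\cup\dots\cup b_s'\cup\one_z\in H^{s+1}(\Gamma_S,C_c(V^\circ,\cJ)). \]
By Lemma \ref{cup}, the element $\theta$ is thus the image in $\Lambda[G]$ of
\begin{equation}\label{lift}
\pm\sum_{z\in\mathcal{Z}}\sigma_z\langle\Eis\cup\xi_z',[\Gamma_S]\rangle\in\Lambda\otimes\cJ.
\end{equation}
This proves the claim. \qed

\subsection{The proof of Theorem \ref{MT1}(iii)}
Put $N=\cJ/I(G)\cJ$. We compute the image of (\ref{lift}) in $\Lambda\otimes N$. The group $G$ acts trivially on $N$, so the factors $\sigma_z$ and the twists of the actions disappear.

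Write $V=k_{v_0}\times V'$. Let $\eta_z\in H^s(\Gamma_S,C_c(V',N))$ be the image of $b_1'\cup\dots\cup b_s'\cup\one_z$. Consider the commutative diagram of $\Gamma_S$-modules with exact rows
\[ \begin{CD}
0 @>>> C_c(k_{v_0}^\times\times V',N) @>>> C_c(V,N) @>>> C_c(V',N) @>>> 0\\
@. @VVV @| @VVV\\
0 @>>> C_c(V^\circ,N) @>>> C_c(V,N) @>>> N @>>> 0.
\end{CD} \]
The surjection in the upper row is restriction to $\{0\}\times V'$, and the right vertical map is evaluation at $0$.

Modulo $I(G)$ the cocycle $b_0$ is $a\mapsto\one_{\cO_{v_0}}-\one_{a\cO_{v_0}}$. Up to sign it represents the extension
\[ 0\longrightarrow C_c(k_{v_0}^\times,\ZZ)\longrightarrow C_c(k_{v_0},\ZZ)\longrightarrow\ZZ\longrightarrow0. \]
The upper row of the diagram is the tensor product of this extension with $C_c(V',N)$. So its connecting homomorphism sends $\eta_z$ to $\pm b_0\cup\eta_z$.

By (\ref{atzero}), evaluation at $0$ sends $\eta_z$ to $\rho=\rho_1\cup\dots\cup\rho_s\in H^s(\Gamma_S,N)$, where $\rho_i$ is the homomorphism
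\[ \Gamma_S\longrightarrow\cI_i/I(G)\cI_i,\qquad a\mapsto\rec_{v_i}(a)-1. \]
The diagram now shows that the image of $\xi_z'$ in $H^{s+1}(\Gamma_S,C_c(V^\circ,N))$ is $\pm\partial\cup\rho$. In particular it does not depend on $z$.

By Lemma \ref{residue} and Proposition \ref{euler}, the image of (\ref{lift}) in $\Lambda\otimes N$ is therefore
\begin{equation}\label{det}
\pm\,h_{k,S\cup L,T}\,\langle\ord_1\cup\dots\cup\ord_r\cup\log_1\cup\dots\cup\log_r\cup\rho_1\cup\dots\cup\rho_s,[\Gamma_S]\rangle.
\end{equation}
The pairing in (\ref{det}) is the determinant of the values of these $2r+s$ homomorphisms on a basis of $\Gamma_S$. To evaluate it we use the exact sequence
\[ 0\longrightarrow\cO^\times_{k,S,T}\longrightarrow\Gamma_S\xrightarrow{(\ord_i)_i}\ZZ^r\longrightarrow\Cl_S^T(k)\longrightarrow\Cl^T_{S\cup L}(k)\longrightarrow0. \]
Extend $u_1,\dots,u_{r+s}$ to a basis of $\Gamma_S$ by elements $\gamma_1,\dots,\gamma_r$. Since $\ord_i(u_j)=0$, the determinant is $\pm\det(\ord_i(\gamma_j))\cdot R^\ell_{K/k,S,T}$. The exact sequence gives
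\[ |\det(\ord_i(\gamma_j))|=h_{k,S,T}/h_{k,S\cup L,T}. \]
Hence (\ref{det}) equals $\pm h_{k,S,T}R^\ell_{K/k,S,T}$. None of the signs depends on $K$. This completes the proof of Theorem \ref{MT1}. \qed

\subsection{The proof of Corollary \ref{MC1}}
By Theorem \ref{MT1}(iii), it is enough to find the primes $\ell$.

Let $F\subset\CC$ be the Galois closure of $k$ over $\QQ$, and let $c\in\Gal(F/\QQ)$ be complex conjugation. Let $\tau_1,\dots,\tau_r:k\to F$ represent the complex places of $k$. Write $W$ for the group of units of $\cO_F[1/\N v_0]$.

The expression $\det(\phi(\tau_iu_j))$ is a polynomial function of the $c$-invariant homomorphism $\phi:W\to\mathbb{R}$. It does not vanish at $\phi=\log|\cdot|$, by Dirichlet's unit theorem. So there is a $c$-invariant homomorphism $\phi:W\to\ZZ$ for which it takes a value $\Delta\ne0$.

Let $p$ be unramified in $F$ and prime to $2\Delta\,\N\ft$, and let $m$ be a power of $p$. Then
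\[ \Gal(F(\mu_m)/\QQ)=\Gal(F/\QQ)\times(\ZZ/m)^\times. \]
As $H^1((\ZZ/m)^\times,\mu_m)=0$, the group $W/W^m$ embeds in $F(\mu_m)^\times/(F(\mu_m)^\times)^m$. The field $F'=F(\mu_m,W^{1/m})$ is Galois over $\QQ$, and Kummer theory identifies $\Gal(F'/F(\mu_m))$ with $\Hom(W,\mu_m)$.

This group has odd order, so $(c,1)$ lifts to an involution $\tilde c$ of $F'$. Fix a generator $\omega$ of $\mu_m$ and let $g\in\Hom(W,\mu_m)$ be the square root of $w\mapsto\omega^{\phi(w)}$. As $\phi$ is $c$-invariant, $g$ commutes with $\tilde c$, and so $(g\tilde c)^2=\omega^\phi$.

By the Chebotarev density theorem, infinitely many primes $\mathfrak{L}$ of $F'$ have Frobenius $g\tilde c$ over $\QQ$. The prime $\ell$ below such an $\mathfrak{L}$ is admissible and congruent to $1$ modulo $m$. The primes of $k$ above it are $\lambda_i=\tau_i^{-1}(\mathfrak{L})$, and
\[ (\tau_iu_j)^{(q-1)/m}\equiv\omega^{\phi(\tau_iu_j)}\pmod{\mathfrak{L}}. \]
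Hence $\det(\log_i(u_j))$ is a unit multiple of $\Delta$ in $\Lambda$, and so is a unit. \qed

\subsection{The proof of Corollary \ref{MC2}}
The analytic class number formula shows that the Rubin--Stark element of $k/k$ relative to $S\setminus\{v_0\}$ is $\pm h_{k,S,T}\,u_1\wedge\dots\wedge u_{r+s}$.

By \cite[\S5]{BKS}, the conjecture ${\rm LTC}(K/k)$ implies the Rubin--Stark conjecture, and also the congruence denoted there by ${\rm B}(K/k/k,S,T,S_\infty(k),S\setminus\{v_0\})$. The latter says the following. Let $\phi_1,\dots,\phi_r$ belong to $\Hom_G(\cO^\times_{K,S,T},\ZZ[G])$. For $u\in\cO^\times_{k,S,T}$ write $\phi_i(u)=\phi_i^G(u)\sum_{\sigma\in G}\sigma$. Then, modulo $I(G)\cJ$,
\[ (\phi_1\wedge\dots\wedge\phi_r)(\epsilon_{K/k,S,T})\equiv\pm h_{k,S,T}\det\bigl(\phi_i^G(u_j)\ \big|\ \rec_{v_i}(u_j)-1\bigr). \]

We take $\phi_i$ to be a lift of $\Log_i$, so that $\phi_i^G\equiv\log_i\pmod m$, and compare with Theorem \ref{MT1}(iii). The last assertion follows from the known cases of ${\rm LTC}(K/k)$ that are listed in \cite[\S3]{BKS}. \qed

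\section{Elliptic units}

In this section we prove Theorem \ref{MT2}. We thus assume that $r=1$, and write $\lambda=\lambda_1$.

Fix a prime $\mathfrak{L}$ of $\overline\QQ\subset\CC$ above $w_1$, with residue field $\FF$. We take $A$ to be the reduction of $\CC/\cO_k$ at $\mathfrak{L}$. Any other curve with complex multiplication by $\cO_k$ is related to $\CC/\cO_k$ by an isogeny of degree prime to $\ell\,\N\ft$, and so gives the same scheme $\cS$. The map $\iota_1$ is reduction modulo $\mathfrak{L}$, and we use the uniformization to identify $V$ with $\bA$.

\subsection{Partial values}
Choose an ideal $\ff$ whose prime divisors are exactly $v_0,\dots,v_s$, which is divisible by the conductor of $K$, and modulo which the units of $k$ are distinct. Let $W_\ff\subset\widehat\cO^\times$ be the subgroup of elements congruent to $1$ modulo $\ff$. Then $U_\ff=U\cap W_\ff$ is infinite cyclic. Let $\varpi$ be its generator with $n=\ord_\lambda(\varpi)>0$, and put $Q=q^n$.

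The function $\varphi_y$ is the sum of the functions $\rec(c)\one_{Z_c}$, where $Z_c=c(1+\ff\widehat\cO)$ and $c$ runs over the classes in $\bA^\times/W_\ff$ with divisor $y$. The group $U$ permutes these terms, with stabilizer $U_\ff$. The projection formula therefore gives
\begin{equation}\label{partial}
\theta^\ell_{K/k,S,T}=\pm\sum_{c\in\bA^\times/\Gamma W_\ff}\langle\Eis\cup\one_{Z_c},[U_\ff]\rangle\,\rec(c).
\end{equation}

We may assume that each $c$ is integral. Let $E_c$ be the reduction of $\CC/c\ff$. The projection $\cS\to A$ lifts to an $\cO_k$-linear map $\pi_c:\cS\to E_c$. Put $x_c=\pi_c(c)$ and $t_c=\pi_c(t)$. Then $Z_c=\pi_c^{-1}(x_c)$.

Fix $\alpha\in m\cO_k$ with $\alpha\equiv1\pmod\ft$, and write $\alpha_*$ for the norm map on functions. Let $h$ be a function on $\CC/c\ff$ with divisor $\N\ft\,([t_c]-[0])$. Then $\alpha_*h=bh$ for a constant $b$. The function
\[ f_c=h^{\N\alpha-1}/b \]
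does not depend on $h$, and satisfies $\alpha_*f_c=f_c$. Its divisor is $d([t_c]-[0])$, where $d=\N\ft\,(\N\alpha-1)$ is prime to $m$. The same recipe applies on $E_c$, and gives the reduction $\bar f_c$ of $f_c$.

The endomorphism $\varpi$ of $E_c$ is purely inseparable of degree $Q$. It is thus the Frobenius of a model of $E_c$ over $\FF_Q$. The points $x_c$ and $t_c$, the endomorphism $\alpha$ and the function $\bar f_c$ are rational for this model.

\begin{lemma}\label{value}
Let $a_c\in\Lambda$ be defined by $\bar f_c(x_c)^{(Q-1)/m}=\zeta^{a_c}$. Then
\[ d\cdot\langle\Eis\cup\one_{Z_c},[U_\ff]\rangle=\pm a_c, \]
with a sign that does not depend on $c$.
\end{lemma}

\begin{proof}
Since $R\Gamma(\cS,j_!\Lambda)=0$, there is a unique class in the $U_\ff$-equivariant cohomology group $H^1_{U_\ff}(\cS\setminus Z_c,j_!\Lambda)$ with residue $\one_{Z_c}$. By definition its restriction to the point $0$ is $\pm\Eis\cup\one_{Z_c}$. We describe this class as an equivariant $\mu_m$-torsor with an invariant trivialization at $t$.

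Pull-back under multiplication by $m$ sends ${\rm Pic}(E_{c/\FF_Q})$ into $m\,{\rm Pic}(E_{c/\FF_Q})$. So there are a divisor $D$ that avoids $0$ and $t_c$, and a function $g$, both defined over $\FF_Q$, such that
\[ \dv(g)=\alpha^*[x_c]-mD\qquad\text{and}\qquad g(t_c)=1. \]
The torsor $y^m=g$ extends over the complement of $\alpha^{-1}(x_c)$. As $\varpi^*g=g^Q$, the endomorphism $\varpi$ lifts to it by $y\mapsto y^Q$. This lift fixes the point $y=1$ above $t_c$.

We pull the torsor back by $\pi_c\circ\alpha^{-1}:\cS\to E_c$. The multiplicities in $\alpha^*[x_c]$ are powers of $q$, so the pull-back has residue $\one_{Z_c}$ and represents the required class. On its fibre above $0$ the element $\varpi$ acts through $g(0)^{(Q-1)/m}$.

Finally, Weil reciprocity gives
\[ g(0)^{-d}=g(\dv\bar f_c)=\bar f_c(\dv g)=(\alpha_*\bar f_c)(x_c)\,\bar f_c(D)^{-m}=\bar f_c(x_c)\,\bar f_c(D)^{-m}. \]
As $\bar f_c(D)\in\FF_Q^\times$, the claim follows on raising this to the power $(Q-1)/m$.
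\end{proof}

\subsection{The proof of Theorem \ref{MT2}}
Write $k(\ff\ft)$ for the ray class field modulo $\ff\ft$. By the main theorem of complex multiplication, $u=f_1(x_1)$ belongs to $k(\ff\ft)$, and $f_c(x_c)$ is the image of $u$ under the inverse of the Artin symbol of $c$.

The group $\bA^\times/\Gamma W_\ff$ is the quotient of $\Gal(k(\ff\ft)/k)$ by the decomposition group of $\lambda$, which has order $n$. For $a\in\FF_Q^\times$ one has $a^{(Q-1)/m}=\N_{\FF_Q/\FF_q}(a)^{(q-1)/m}$. Hence (\ref{partial}) and Lemma \ref{value} give
\begin{equation}\label{almost}
d\cdot\theta^\ell_{K/k,S,T}=\pm\Log_1\bigl(\N_{k(\ff\ft)/K}(u)\bigr).
\end{equation}
Here $\Log_1$ is extended, by the same formula, to all elements of $K$ that are units above $\lambda$.

We now use two classical facts, for which see \cite[\S\S15.4--15.5]{Ka} and \cite[\S2]{BH}. First, as $\ft\nmid6$, there is a function ${}_\ft\Theta$ on $\CC/\ff$ with divisor $\N\ft\,[0]-\sum_{\ft t'=0}[t']$ that is fixed by $\alpha_*$. Second, by Kronecker's second limit formula, the elliptic unit $\N_{k(\ff)/K}({}_\ft\Theta(x_1))$ is equal, up to a root of unity, to $\sigma(\epsilon_{K/k,S,T})^{\pm1}$ for some $\sigma\in G$.

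The group $\Gal(k(\ff\ft)/k(\ff))\cong(\cO_k/\ft)^\times$ permutes the choices of $t$ simply transitively. The product of the functions $f_1$ over these choices has the same divisor as ${}_\ft\Theta^{-d}$. Both functions are fixed by $\alpha_*$, so their ratio is a root of unity. Hence, up to a root of unity of $K$, one has
\[ \N_{k(\ff\ft)/K}(u)=\sigma(\epsilon_{K/k,S,T})^{\pm d}. \]
By our hypothesis on $m$, the map $\Log_1$ kills the roots of unity of $K$. Since $d$ is a unit in $\Lambda$, the theorem follows from (\ref{almost}). \qed

\begin{remark}
For $r>1$ the missing ingredient is an Artin formalism. Conjecture \ref{conj} predicts a relation between the element constructed over a finite extension of $k$ and the norm of an element constructed over $k$. For classical Stickelberger elements this relation comes from the Euler product, and we know of no geometric substitute for it.
\end{remark}

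\end{document}
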